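\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Real}{{\mathbb R}}
\newcommand{\Rational}{{\mathbb Q}}
\newcommand{\Integral}{{\mathbb Z}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}

\title[Fully marked surfaces]{Fully marked surfaces are compact leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sF$ be a transversely oriented taut foliation on an oriented closed hyperbolic $3$--manifold. Suppose that the Euler class of $\sF$ attains Thurston's bound on an incompressible surface $S$. We show that $S$ is a union of leaves of a taut foliation whose plane field is homotopic to that of $\sF$. Gabai and Yazdi proved this for some surface homologous to $S$, and conjectured that changing the surface is sometimes necessary. Our theorem disproves their conjecture. The main tool is a construction inside a solid torus that resembles Liu's medley construction.
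\end{abstract}

\maketitle

\section{Introduction}

The fully marked surface theorem of Gabai and Yazdi \cite{GY} is one half of the disproof of Thurston's Euler class one conjecture, the other half being \cite{Yazdi}. It produces compact leaves in a prescribed homology class, but not in a prescribed isotopy class. Its authors conjectured that this limitation cannot be removed.

To state their conjecture, let $\sF$ be a taut foliation on an oriented closed hyperbolic $3$--manifold $M$. All foliations in this paper are transversely oriented. An embedded, oriented, closed, incompressible surface $S\subset M$ without sphere components is said to be (algebraically) \emph{fully marked} if
$$|\langle e(\sF),[S]\rangle|=-\chi(S).$$
The surface is allowed to be disconnected.

\begin{conjecture}[Gabai--Yazdi \cite{GY}]\label{GY_conjecture}
There exist a closed hyperbolic $3$--manifold $M$, a taut foliation $\sF$ on $M$, and a fully marked surface $S$, such that $S$ is not a union of leaves of any taut foliation whose oriented plane field is homotopic to that of $\sF$.
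\end{conjecture}

We show that no such example exists.

\begin{theorem}\label{main}
Let $M$ be an oriented closed hyperbolic $3$--manifold. Suppose that $\sF$ is a taut foliation on $M$, and that $S$ is a fully marked surface. Then there exists a taut foliation $\sG$ on $M$, such that every component of $S$ is a leaf of $\sG$, and such that the oriented plane fields of $\sF$ and $\sG$ are homotopic. If $\langle e(\sF),[S]\rangle=\chi(S)$, then $S$ is oriented as a union of leaves.
\end{theorem}

As in \cite{GY}, the foliations in this statement have smooth leaves and continuous tangent planes. Theorem \ref{main} is proved in Section \ref{Sec-proof}.

The theorem of Gabai and Yazdi \cite[Theorem 1.1]{GY} has the same hypothesis, and reaches the same conclusion for some surface $S'$ homologous to $S$. This is also the form stated in the recent survey \cite{Yazdi_survey}. It gives Theorem \ref{main} when $S$ is the unique norm-minimizing surface in its homology class. Our proof borrows ideas from theirs, but does not invoke their theorem.

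One consequence is that the realization of a class of dual norm one can be tested on any single norm-minimizing surface that it fully marks. There is no need to classify the other surfaces.

\begin{corollary}\label{main_face}
Let $M$ be an oriented closed hyperbolic $3$--manifold, and $S$ be a nonempty incompressible norm-minimizing surface without sphere components. Consider the taut foliations that contain $S$ as an oriented union of leaves. The set of homotopy classes of their plane fields depends only on the open face of the Thurston norm ball whose cone contains $[S]$.
\end{corollary}

Another consequence concerns the medley construction of Liu \cite{Liu}, which stacks foliations along compact leaves in a cyclic cover. In \cite[Section 5]{Liu}, the available leaves vary from one foliation to another, so a preliminary cover and an auxiliary foliation are brought in to connect them. Both can now be omitted.

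\begin{corollary}\label{main_medley}
Let $M$ be an oriented closed hyperbolic $3$--manifold, and $z\in H_2(M;\Integral)$ be primitive. Suppose that $\sF_1,\cdots,\sF_m$ are taut foliations with $\langle e(\sF_i),z\rangle=-\|z\|_{\mathrm{Th}}$. Then the $m$--cyclic cover $\kappa\colon M'\to M$ dual to $z$ carries a taut foliation whose Euler class has transfer $e(\sF_1)+\cdots+e(\sF_m)$. If $b_1(M')=b_1(M)$, its real Euler class is the pullback of the average of the $e(\sF_i)$.
\end{corollary}

Both corollaries are proved in Section \ref{Sec-applications}.

\subsection*{Ingredients}
One would like to cut $M$ along $S$ and insert a foliated block with $S$ as its middle leaf. This may create Reeb components, which arise from solid tori bounded by annuli in $S$ and annuli in leaves. The plan and the obstruction both come from \cite{GY}, where the surface is changed to get around such solid tori.

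We keep the surface and refoliate the solid tori instead. A similar counting principle appears in \cite{Liu}. If foliated blocks are stacked along leaves, and if there is little enough homology, then the Euler class depends on how many blocks of each kind are used, and not on their arrangement. In a solid torus, we stack positive and negative saddle blocks along annular leaves. Here a count determines even the homotopy class of the plane field. We may therefore rearrange the blocks so that prescribed annuli of $S$ become leaves. The tautness of $\sF$ ensures that the required number of blocks of each sign is nonnegative.

Several supporting arguments adapt known techniques. The infinite concatenation in Section \ref{Sec-holonomy} elaborates on a trick of Gabai \cite{Gabai_suspensions}. Saddle blocks go back to Thurston \cite{Thurston}, and their Euler classes are central to \cite{Yazdi}. Lemma \ref{structure} is an instance of the division into vertical and horizontal parts studied by Brittenham \cite{Brittenham}. In Section \ref{Sec-spinning}, we push holonomy along a directed graph and treat its cycles separately, as Li does for laminar branched surfaces \cite{Li}; closed transversals play a similar role in \cite{GY}.

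\subsection*{Organization}
Section \ref{Sec-preliminary} collects background on foliations. Section \ref{Sec-holonomy} constructs a holonomy that solves all our matching problems at once. Section \ref{Sec-medley} develops medleys in a solid torus, and Section \ref{Sec-spinning} constructs the block to be inserted elsewhere. Section \ref{Sec-proof} proves Theorem \ref{main}, and Section \ref{Sec-applications} derives the corollaries.

\section{Taut foliations}\label{Sec-preliminary}

This preliminary section fixes terminology and lists the standard facts that we use. General references are \cite{CC,HH}.

Our constructions are carried out with topological foliations, and transversality is meant topologically. A \emph{height function} is a local transverse coordinate that increases in the positive direction. A compact surface transverse to a foliation has a collar in which the foliation is a product. A foliation transverse to the boundary admits a positively transverse flow tangent to the boundary, and such a flow can be prescribed near a closed subset; see \cite{Siebenmann,HH}.

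\begin{theorem}[Calegari, Goodman, Novikov]\label{basic}
Let $\sF$ be a topological foliation on an oriented closed hyperbolic $3$--manifold.
\begin{enumerate}
\item $\sF$ is isotopic to a foliation with smooth leaves and continuous tangent planes.
\item $\sF$ is taut if and only if it has no torus leaf.
\item If $\sF$ is taut, then its leaves are $\pi_1$--injective and lift to properly embedded planes in the universal cover. Moreover, no closed transversal is null-homotopic.
\end{enumerate}
\end{theorem}

See \cite{Calegari,Goodman,Novikov} and \cite{CC}.

\begin{theorem}[Roussarie, Thurston]\label{position}
In the setting of Theorem \ref{main}, suppose $\langle e(\sF),[S]\rangle=\chi(S)$. After an isotopy, each component of $S$ either is a leaf, or is transverse to $\sF$ except at finitely many saddles. The transverse orientations of $S$ and $\sF$ agree at all tangencies.
\end{theorem}

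See \cite{Thurston}, and \cite{Gabai_volume,Yazdi_survey} for the present regularity.

A surface foliation that has only saddle singularities and is transverse to the boundary admits arbitrarily fine \emph{adapted triangulations}. This means that the saddles are vertices, and that on each triangle a height function is topologically conjugate to an affine function with distinct values at the vertices. We direct the edges upward. Every vertex then has an incoming edge and an outgoing edge. By the Euler--Poincar\'e formula, a simple closed curve made of leaves and saddles does not bound a disk.

Put $I=[0,1]$. A \emph{foliated $I$--bundle} over $L$ is a foliation of $L\times I$ transverse to the fibers, with $L\times\partial I$ consisting of leaves. Any leaf $L$ can be \emph{blown up}, that is, replaced with any foliated $I$--bundle over $L$. The result is a foliation of the same manifold, transverse to the same flow \cite{Gabai_suspensions}. A \emph{packet} is an embedded foliated $I$--bundle over a compact leaf, or a single compact leaf.

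\begin{theorem}[Haefliger]\label{packets}
Let $X$ be an oriented compact connected $3$--manifold that is not an annulus bundle over a circle. For any foliation transverse to $\partial X$, the compact annular leaves are contained in finitely many disjoint packets over annuli.
\end{theorem}

This is a standard form of the closedness of the set of compact leaves; see \cite{Haefliger} and \cite[Volume I, Chapter 6]{CC}. On each outer side of such a packet, the holonomy has no nearby fixed point, since a fixed point would give another annular leaf. Hence there are arbitrarily close parallel annuli which are transverse to the foliation and are foliated by spanning arcs. We call them \emph{trimming annuli}.

Consider a foliation $\sK$ of a torus with a closed leaf of oriented slope $h$. A \emph{Reeb annulus} is an annulus bounded by closed leaves, with no closed leaf inside, whose boundary is transversely oriented all \emph{inward} or all \emph{outward}. Its \emph{sign} is $\epsilon\in\{+,-\}$ if its positive simple closed transversals are homotopic to $\epsilon h$. There are finitely many Reeb annuli, alternately inward and outward. Between consecutive ones lies a foliated $I$--bundle over a circle, or a single closed leaf. We denote
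$$a_\epsilon(\sK)=\#\{\text{inward Reeb annuli of sign }\epsilon\}.$$

\begin{lemma}\label{disks}
Let $\sF$ be a taut foliation on an oriented closed hyperbolic $3$--manifold $M$, and $V\subset M$ be a solid torus with transverse boundary. If some simple closed transversal in $\partial V$ meets every leaf of $\sF|_{\partial V}$, then $V$ is foliated by meridian disks.
\end{lemma}

\begin{proof}
The foliation of $\partial V$ is a suspension, so its lift to the plane has leaf space $\Real$. If the meridian acted on this line without fixed points, it would be homotopic to a closed transversal, contrary to Theorem \ref{basic}. So some leaf in $\partial V$ is a meridian, and it bounds a disk in a leaf of $\sF$. An innermost subdisk with respect to $\partial V$ lies in $V$, since $M$ has no nonseparating sphere. The Reeb stability theorem finishes the proof.
\end{proof}

We need homotopy classes of plane fields for topological foliations. Let $X$ be a compact $3$--manifold, with a foliation $\sF$ transverse to $\partial X$. Take a map $X\to X$, very close to the identity, that moves each point to the positive side of its plaque. Any two such maps are joined by a small homotopy of such maps, by interpolating linearly in one chart at a time.

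Through the exponential map, fixed-point-free maps close to the identity correspond to nowhere vanishing vector fields that point weakly inward along $\partial X$. Thus $\sF$ determines a homotopy class $[\sF]$ of such fields. The description by maps shows that $[\sF]$ is invariant under isotopy, and can be computed in any smooth structure. When $X$ is closed and $\sF$ has continuous tangent planes, $[\sF]$ is the class of the positive normal field.

\begin{lemma}\label{gluing}
Let a closed $3$--manifold be the union of compact submanifolds $N$ and $\cU$ along their common boundary, and let $\sF$ and $\sG$ be foliations transverse to that boundary. Suppose that $\sF|_N$ and $\sG|_N$ share a positively transverse flow tangent to $\partial N$. If $[\sF|_{\cU}]=[\sG|_{\cU}]$, then $[\sF]=[\sG]$.
\end{lemma}

\begin{proof}
Extend a small time map of the flow over $\cU$, once for $\sF$ and once for $\sG$. The resulting vector fields agree on $N$, and are homotopic on $\cU$ through weakly inward fields. The nonzero weakly inward vectors at a boundary point form a contractible space. So the homotopy can be made stationary on $\partial\cU$.
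\end{proof}

\section{Absorbing holonomy}\label{Sec-holonomy}

In this section, all maps are increasing homeomorphisms of compact intervals, and $\sim$ denotes conjugacy. The conjugacy class of a map is determined by its fixed set together with the direction of motion in each gap, up to increasing homeomorphism. We denote by $s$ a map without interior fixed points, and by $f*g$ the map obtained by placing $f$ and $g$ on adjacent intervals. For a countable set $E$ of interior fixed points of $f$, let $f[E,\tau]$ be obtained by replacing each point of $E$ with an interval that carries a copy of $\tau$.

\begin{lemma}\label{absorbing}
For any pairs $(f_1,E_1),\cdots,(f_k,E_k)$ as above, there exists a map $\sigma$ such that
\begin{equation}\label{sigma}
\sigma\sim\sigma^{-1}\sim\sigma*s*\sigma\sim\sigma*s^{-1}*\sigma,
\end{equation}
and such that $\sigma*f_j[E_j,\sigma]*\sigma\sim\sigma$ for every $j$.
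\end{lemma}

\begin{proof}
Add $(s,\emptyset)$ to the list. Color the gaps of the middle-thirds Cantor set by the symbols $(j,\pm)$, so that every color occurs between any two gaps. Given $\tau$, let $\Theta(\tau)$ fix the Cantor set, and act on each gap of color $(j,\pm)$ as a copy of $f_j[E_j,\tau]^{\pm1}$. We choose the inserted intervals independently of $\tau$, and make all copies by affine rescaling. Then $\Theta$ is a contraction for the complete metric
$$\max\left(\|\tau_1-\tau_2\|_\infty,\|\tau_1^{-1}-\tau_2^{-1}\|_\infty\right).$$
Let $\sigma$ be its fixed point.

Each of $\sigma$, $\sigma^{-1}$, and $\sigma*f_j[E_j,\sigma]^{\pm1}*\sigma$ fixes a Cantor set containing the endpoints. Each acts on the gaps by copies of the maps $f_i[E_i,\sigma]^{\pm1}$, with all of these occurring between any two gaps. A back-and-forth argument matches the gaps in order and color, and yields the asserted conjugacies.
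\end{proof}

\begin{lemma}\label{bundles}
Suppose $\sigma\sim\sigma^{-1}$. Let $L$ be an orientable connected surface, possibly noncompact, other than a closed disk. Then there exists a foliated $I$--bundle over $L$ whose holonomy along every boundary circle is conjugate to $\sigma$.
\end{lemma}

\begin{proof}
Embed $\sigma$ in a flow $\sigma^t$ with the same fixed set, so that $\sigma^t\sim\sigma$ for all $t\neq0$. If $L$ is compact with exactly one boundary circle, then $L$ has positive genus, and it suffices to note that $\sigma=\sigma^2\sigma^{-1}$ is a commutator. Otherwise, every boundary circle is nonzero in $H_1(L;\Rational)$. This space has countable dimension, so it admits an injective homomorphism $\lambda$ to $\Real$. Use the holonomy $\gamma\mapsto\sigma^{\lambda(\gamma)}$.
\end{proof}

\section{The medley construction in a solid torus}\label{Sec-medley}

In this section, $U$ is a solid torus, and $h$ is an oriented slope on $\partial U$ other than the meridian. There is a linear circle action on $U$ whose boundary orbits have slope $h$, and it is unique up to isotopy. Its quotient is a disk $D$ with at most one cone point. We denote its generating field by $\partial_\theta$.

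\begin{definition}\label{medley}
Take a nonempty finite family of disjoint, transversely oriented, properly embedded arcs in $D$, missing the cone point. Thicken them to \emph{bands}, possibly of width zero. The remaining pieces of $D$ are called \emph{polygons}, and their frontier arcs are called \emph{sides}. Assign a sign $\epsilon(Q)$ to each polygon $Q$.

Over each band, put a foliated $I$--bundle over an annulus, with the given transverse orientation. Over each polygon $Q$, take the foliation by meridian disks, transversely oriented by $\epsilon(Q)\partial_\theta$. Spin it toward the annulus over each side, in the direction that matches the transverse orientation of that side. A foliation of $U$ isotopic to one obtained in this way is called a \emph{medley} of slope $h$.
\end{definition}

Up to isotopy, a medley is smooth and invariant under the circle action. Indeed, near a band with positive transverse coordinate $x$, we may define it by $dx+g(x)\,d\theta$. The zeros and signs of the smooth function $g$ record the holonomy over the band and the signs of the adjacent polygons.

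Let $o(Q)$ be the number of sides of $Q$ that are transversely oriented out of $Q$. For a medley $\sF$, given with its polygons, we define
$$J_\epsilon(\sF)=\sum_{\epsilon(Q)=\epsilon}\left(1-o(Q)\right).$$

\begin{lemma}\label{counting}
Every medley $\sF$ satisfies
$$J_+(\sF)+J_-(\sF)=1\quad\text{and}\quad J_\epsilon(\sF)\leq a_\epsilon(\sF|_{\partial U}).$$
Suppose that $\sF$ and $\sG$ are medleys of slope $h$ with $J_+(\sF)=J_+(\sG)$. If there is a cone point, suppose also that the polygons containing it have the same sign. Then $[\sF]=[\sG]$.
\end{lemma}

\begin{proof}
A polygon contributes positively to $J_\epsilon$ only if all its sides point inward. It then contributes $1$, and each arc in which it meets $\partial D$ lies under an inward Reeb annulus of the same sign. This proves the inequality.

Choose an invariant vector field $v$ that is positively transverse to $\sF$ and strictly inward along $\partial U$. Let $w$ be its projection to $D$. We arrange that $w$ crosses the bands positively, has isolated zeros, and is radial near the cone point. By the Poincar\'e--Hopf formula, the total index of $w$ in a polygon $Q$ is $1-o(Q)$, where the cone point counts as an ordinary zero of index $1$. The total index in $D$ is $1$, which proves the equality. Over any zero in $Q$, the field $v$ is a positive multiple of $\epsilon(Q)\partial_\theta$.

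Now take such fields for $\sF$ and $\sG$, using the same circle action. Homotope both to the inward normal along $\partial U$, through strictly inward fields. By the assumption on signs, we can also make them agree near the exceptional orbit. Let $D^\circ$ be $D$ with a small neighborhood of the cone point removed, if there is one. The two fields are sections of an oriented $S^2$--bundle over $D^\circ$ that agree on $\partial D^\circ$. The only obstruction to a homotopy between them lies in $H^2(D^\circ,\partial D^\circ;\Integral)\cong\Integral$. It is the difference of their intersection numbers with the section $\partial_\theta$, which is $\pm(J_+(\sF)-J_+(\sG))=0$.
\end{proof}

\begin{lemma}\label{structure}
Let $\sF$ be a taut foliation on an oriented closed hyperbolic $3$--manifold $M$, and $U\subset M$ be a solid torus with transverse boundary. Suppose that $\partial U$ contains a simple closed transversal of slope $h$, and that some leaf of $\sF|_U$ contains a loop essential in $M$. Then $\sF|_U$ is a medley of slope $h$.
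\end{lemma}

\begin{proof}
The slope $h$ is essential in $M$, so $\pi_1(U)$ injects into the torsion-free group $\pi_1(M)$. Since $U$ is not foliated by disks, some leaf in $\partial U$ misses the given transversal (Lemma \ref{disks}). By the Poincar\'e--Bendixson theorem, $\partial U$ contains a closed leaf of slope $h$. Hence all its closed leaves have that slope.

Let $L$ be a leaf of $\sF|_U$ that contains a loop essential in $M$. A lift of $L$ lies in a properly embedded plane, which is invariant under a finite index subgroup of $\pi_1(U)$. That subgroup acts cocompactly on the universal cover of $U$, so $L$ is compact. The boundary circles of $L$ are essential, so $L$ is $\pi_1$--injective. Therefore $L$ is an annulus.

Enclose these annuli in finitely many disjoint packets (Theorem \ref{packets}). They are incompressible and have boundary slope $h$, so after an isotopy the packets lie over bands in $D$. Let $V$ be the solid torus over a remaining polygon. Cut off collars of its annular leaves along trimming annuli, obtaining a smaller solid torus $V'$. The annuli $V'\cap\partial U$ have transverse boundary and contain no closed leaves. They are therefore foliated by spanning arcs, as are the trimming annuli.

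Lemma \ref{disks} now shows that $V'$ is foliated by meridian disks. Its corner circles are parallel closed transversals, so we can choose product coordinates in which they are orbits of a linear action. In each removed collar, the leaves spiral onto an annulus with fixed-point-free holonomy. Thus $V$ is foliated as in Definition \ref{medley}. Finally, the gluing maps between the pieces can be made equivariant by leaf-preserving isotopies near the annular leaves.
\end{proof}

The next lemma rearranges a medley so that given annuli become leaves.

\begin{lemma}\label{refilling}
Let $\sF$ be a medley of slope $h$, and let $\sigma$ satisfy \eqref{sigma}. Let $\cA\subset U$ be a nonempty finite union of disjoint, properly embedded, transversely oriented annuli of boundary slope $h$. Suppose that $\sK$ is a foliation of $\partial U$ with the following properties.
\begin{enumerate}
\item The circles of $\partial\cA$ are leaves of $\sK$, with matching transverse orientations, and they miss the Reeb annuli.
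\item After removing the open Reeb annuli and cutting along $\partial\cA$, every remaining piece is a foliated $I$--bundle with holonomy conjugate to $\sigma$.
\item $a_\epsilon(\sK)\geq a_\epsilon(\sF|_{\partial U})$ for both signs $\epsilon$.
\end{enumerate}
Then $\sK$ extends to a medley $\sG$, such that $\cA$ is a union of leaves of $\sG$, and such that $[\sG]=[\sF]$.
\end{lemma}

\begin{proof}
Choose the circle action so that $\cA$ lies over arcs in $D$, and the Reeb annuli lie over intervals in $\partial D$. Put $a=a_+(\sK)+a_-(\sK)$. The transverse orientation of an arc points clockwise at one end and counterclockwise at the other, so $a\geq1$. The $2a$ Reeb intervals are separated by $2a$ other intervals, which we call \emph{corners}. The corners are directed alternately clockwise and counterclockwise.

For each Reeb interval, draw a nearby parallel arc joining the two adjacent corners. It cuts off a polygon with one side, which we call a \emph{cap}. The rest of $D$ is a $2a$--gon. Every arc drawn so far, including those under $\cA$, joins oppositely directed corners. So $\cA$ cuts the $2a$--gon into polygons with even numbers of sides. Add more arcs between oppositely directed corners, until only bigons and quadrilaterals remain. There are then exactly $a-1$ quadrilaterals. By adding one more arc parallel to a side, we can arrange that the cone point, if any, lies in a bigon. Orient all the arcs transversely according to the corners.

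Give each cap the sign of its Reeb annulus. Give the bigon containing the cone point the sign that this point has in $\sF$, and give the other bigons arbitrary signs. Put
$$d_\epsilon=a_\epsilon(\sK)-J_\epsilon(\sF).$$
By Lemma \ref{counting} and property (3), we have $d_\epsilon\geq0$ and $d_++d_-=a-1$. So we can declare $d_+$ of the quadrilaterals positive and the other $d_-$ negative. Thicken each arc under $\cA$ to a band with holonomy $\sigma*\sigma$, whose middle leaf is the given annulus. Thicken every other arc to a band with holonomy $\sigma$. This defines a medley $\sG$.

The sides of a bigon or a quadrilateral point alternately inward and outward. Hence an inward cap contributes $1$ to the count, an outward cap or a bigon contributes $0$, and a quadrilateral contributes $-1$. We obtain
$$J_\epsilon(\sG)=a_\epsilon(\sK)-d_\epsilon=J_\epsilon(\sF),$$
so $[\sG]=[\sF]$ by Lemma \ref{counting}.

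It remains to match the boundary. The Reeb annuli of $\sG|_{\partial U}$ correspond to those of $\sK$, with the same directions and signs. Each piece as in property (2) has holonomy of the form $\sigma*s^{\pm1}*\sigma*\cdots*s^{\pm1}*\sigma$, which is conjugate to $\sigma$. So there is a homeomorphism of $\partial U$ that carries $\sG|_{\partial U}$ to $\sK$, piece by piece, and preserves each circle of $\partial\cA$ with its orientation. It is isotopic to a power of the Dehn twist along $h$.

That twist is represented by a homeomorphism preserving $\sK$: on one side of a closed leaf, slide once around along the leaves, tapering off nearby. So we may assume that our homeomorphism is isotopic to the identity, through maps preserving $\partial\cA$. Extending this isotopy over a collar, while preserving $\cA$, we obtain $\sG|_{\partial U}=\sK$.
\end{proof}

\section{Spinning along a surface}\label{Sec-spinning}

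In this section, $\Sigma$ is an oriented compact surface, and $\sF$ is a foliation of $\Sigma\times[-1,1]$ positively transverse to the fibers. We assume that the induced foliation $\sL$ on $\Sigma=\Sigma\times\{0\}$ has only saddle singularities and is transverse to $\partial\Sigma$.

Take a fine adapted triangulation, and thicken it to a handle decomposition, with one $i$--handle for each $i$--simplex. Let $q\colon\Sigma\to\Sigma$ collapse each handle onto its simplex. This map has connected point preimages, and is monotone of degree one on each boundary circle. Define a section $\Sigma'$ by taking, over each $x$, the point in the plaque through $q(x)$. Over a $0$--handle, $\Sigma'$ lies in a plaque. Over a $1$--handle, its height depends only on the position along the edge.

By a \emph{trench} in a product over $\Sigma$, we mean the region between two disjoint sections over an annulus in the interior of $\Sigma$, whose core is a closed transversal of $\sL$. The two sections are its \emph{floor} and \emph{ceiling}, and the two vertical annuli are its \emph{walls}.

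\begin{lemma}\label{spinning}
Let $B$ be a new copy of $\Sigma\times[-1,1]$. There exist finitely many disjoint trenches in the interior of $B$, and a foliation $\sH$ of the complement of their interiors, with the following properties.
\begin{enumerate}
\item $\sH$ is transverse to the fibers, and the floors and ceilings lie in leaves.
\item $\sH$ is the horizontal product foliation in a neighborhood of $\Sigma\times\{0\}$ that misses the trenches.
\item Near $\Sigma\times\{1\}$, $\sH$ is a copy of $\sF$ just below $\Sigma'$. Near $\Sigma\times\{-1\}$, it is a copy of $\sF$ just above $\Sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, it suffices to construct the upper half $\Sigma\times I$. The foliation is prescribed near the top, and the bottom is to consist of leaves.

Over a handle, we use the level sets of a continuous function that is strictly increasing on the fibers, is constant on the bottom, and agrees with a height function of $\sF$ near the top. Once the constant and the height function are fixed, these conditions are convex. Hence such a function extends over the handle from finitely many boundary arcs, or from the whole boundary. In this way, we foliate first over the $2$--handles, and then over the $1$--handles.

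Over the boundary of the $0$--handle at an interior vertex $v$, we now have a foliated $I$--bundle. Its holonomy $g_v$ is the identity near the top. The foliation extends over that handle if $g_v$ is trivial. At a boundary vertex there is no obstruction, since the foliation is prescribed only over an arc.

Choose one outgoing edge at each interior vertex. The chosen edges form disjoint directed cycles, together with trees directed toward these cycles or toward boundary vertices. Let $v\to v'$ be a tree edge. Over its $1$--handle, the part below the level of $v$ is foliated as a product. Change the parallel transport across the width of this handle by a homeomorphism that cancels $g_v$. This leaves the foliation near the top unchanged, and affects no other vertex except $v'$. Working from the tips of the trees toward their roots, we extend the foliation over all the $0$--handles off the cycles.

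Let $\gamma$ be one of the cycles. It is a closed transversal of $\sL$. Its handles form an annulus $C$, and we discard the foliation over the interior of $C$. Identify the universal cover of $\gamma$ with $\Real$, so that the deck transformation adds $1$. Over the universal cover of $C$, this gives a height function $H$ near the top. Along each boundary line of the top, $H$ is nondecreasing and onto $\Real$.

Over such a line, a leaf that leaves the top in the forward direction never returns to it. So $H$ extends along these leaves. In the fiber over $x$, they fill an interval $(b(x),1]$, and $H$ tends to $-\infty$ at $b(x)$. The graph of $b$ descends to a closed leaf. Extend $b$ to a section over $C$ below the top. Above this section, extend the function $\exp H$ so that it vanishes on the section, increases strictly on the fibers, keeps its values near the top, and is multiplied by $\exp(1)$ under the deck transformation. These conditions are again convex. The level sets foliate the region above $b$, with the graph of $b$ in a leaf.

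Finally, attach a horizontally foliated collar beneath the bottom. For each cycle, enlarge the unfoliated region below $b$ halfway down into this collar, so that it becomes a trench. Rescaling the fibers completes the construction.
\end{proof}

\section{Realizing the surface}\label{Sec-proof}

We now prove Theorem \ref{main}. Reversing the orientation of $S$ if necessary, we put $S$ in the position given by Theorem \ref{position}. Components that are already leaves will not be disturbed. We set them aside, and let $S$ denote the union of the others, which we may assume to be nonempty.

The positive normals of $S$ and $\sF$ are nowhere opposite. Hence $S$ has a collar $S\times[-1,1]$ whose fibers are positively transverse to both. Let $\sL$ be the induced singular foliation on $S$.

\begin{lemma}\label{annuli}
After blowing up finitely many leaves and moving $S$ within its collar, we may assume the following.
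\begin{enumerate}
\item $\sL$ has only saddle singularities, and each lies in a simply connected leaf of $\sF$. There is no cycle of saddle connections.
\item There is a finite union $\cA\subset S$ of disjoint, pairwise nonisotopic, essential annuli, with boundary transverse to $\sL$ and containing no saddles. Each annulus contains a closed leaf of $\sL$, and $\cA$ contains all the closed leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a fine adapted triangulation. The fundamental group of a leaf is countable and left-orderable, so it acts on $I$ with a free orbit. Blow up the leaves through the vertices using such actions. This preserves $[\sF]$ and creates no torus leaf. Place each vertex on a simply connected leaf in its inserted interval. Extend to a section of the collar, with monotone height on each edge and topologically affine height on each triangle. The order of the heights of adjacent vertices is unchanged, so the singularities are still saddles. An embedded cycle of saddle connections would be null-homotopic in $M$, and would therefore bound a disk in $S$. This is impossible, which proves (1).

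The closed leaves are disjoint and essential, so they fall into finitely many isotopy classes of transversely oriented curves. Two in the same class cobound an annulus, which a directed edge can enter only through one of them and leave only through the other. Their numbers of intersections with that edge thus differ by at most $1$. It follows that closed leaves cross the triangulation in only finitely many patterns. Any sequence of them therefore subconverges to an essential closed path in a leaf of $\sF$. By (1), this path avoids the saddles, so it is a closed leaf of $\sL$.

Consequently, the closed leaves in each unoriented isotopy class span a compact annulus, or a single circle. This set contains no saddles, by the Poincar\'e--Hopf formula. The holonomy on its outer sides has no nearby fixed points, so a slight enlargement has transverse boundary. This proves (2).
\end{proof}

Put $\Sigma=S\setminus\mathrm{int}(\cA)$. Each component of $\Sigma$ is $\pi_1$--injective in $M$ and has negative Euler characteristic. In particular, none is contained in a solid torus.

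\begin{lemma}\label{tori}
There exists a finite union $\cU\subset M$ of disjoint solid tori with boundary transverse to $\sF$, such that the following properties hold for $N=M\setminus\mathrm{int}(\cU)$.
\begin{enumerate}
\item $S\cap\cU=\cA$, these annuli are properly embedded in $\cU$, and every component of $\cU$ contains at least one of them.
\item On every component of $\cU$, the foliation $\sF$ is a medley with the slope of $\partial\cA$.
\item Every compact leaf of $\sF|_N$ has negative Euler characteristic.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cU_0=\cA\times[-1,1]$ be a thin neighborhood in which $\sF$ is the product of $\sL|_{\cA}$ with an interval. Its boundary is transverse to $\sF$. The closed leaves in $\partial\cU_0$ are parallel to the closed transversals $\partial\cA$, and hence are disjoint from them. Put $N_0=M\setminus\mathrm{int}(\cU_0)$.

A compact annular leaf of $\sF|_{N_0}$ misses $\partial\Sigma$ and the saddles. It could therefore meet $\Sigma$ only in closed leaves of $\sL$, and there are none. Enclose all such leaves in finitely many disjoint packets (Theorem \ref{packets}). These packets also miss $\Sigma$, since otherwise one of them would contain a component of $\Sigma$. Enlarge them slightly, out to trimming annuli, and let $Z$ be their union with $\cU_0$. Then $\partial Z$ is transverse to $\sF$. Each of its components is a torus, assembled from annuli whose cores are essential in $M$.

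In a closed hyperbolic $3$--manifold, an embedded torus either bounds a solid torus or lies in a ball. So every component of $\partial Z$ bounds a solid torus. Let $Z_i$ be a component of $Z$. Some complementary region of $Z_i$ contains a component of $\Sigma$, and so is not a solid torus. The boundary of that region therefore bounds a solid torus $U_i\supset Z_i$.

Since $U_i$ contains no component of $\Sigma$, its interior misses $\Sigma$. Every other $Z_j$ is adjacent to a component of $\Sigma$, and so lies outside $U_i$. Hence the $U_i$ are disjoint, and their union $\cU$ satisfies (1). Property (2) follows from Lemma \ref{structure}, because $\cA$ contains closed leaves of $\sL$.

The closed leaves in $\partial\cU$ are parallel to the boundary circles of the trimming annuli there. They can neither cross these closed transversals nor lie within a trimming annulus. So they lie in $\partial\cU_0$. Any compact annular leaf of $\sF|_N$ would thus be an annular leaf of $\sF|_{N_0}$, and all of those lie in $\mathrm{int}(\cU)$. There are no disk leaves, since the closed leaves in $\partial\cU$ are essential. There are no sphere or torus leaves, by Theorem \ref{basic}. This proves (3).
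\end{proof}

The leaves that we set aside miss $\cU$, provided that the neighborhoods above are thin enough. Indeed, they miss $\cU_0$, so they cannot enter a packet, and they cannot lie in a solid torus.

Near each circle of $\partial\Sigma$, the foliation is a product by disks. In each disk, both $\partial N$ and the collar annulus over that circle appear as arcs crossing $S$ at the same point. By a leaf-preserving isotopy fixing $S$, we make $\partial N$ agree with the collar annulus near that circle. After shrinking the collar, we extend its fibers over $\Sigma$ to a flow $\Phi$ on $N$, positively transverse to $\sF$ and tangent to $\partial N$.

\begin{lemma}\label{outside}
There exist a map $\sigma$ satisfying \eqref{sigma} and a foliation $\sG_N$ of $N$, with the following properties.
\begin{enumerate}
\item $\sG_N$ is positively transverse to $\Phi$, and $\Sigma$ is a union of leaves.
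\item For every component $U$ of $\cU$, the foliation $\sK=\sG_N|_{\partial U}$ satisfies the hypotheses of Lemma \ref{refilling}, with respect to $\sF|_U$ and $\cA\cap U$.
\item Every compact leaf of $\sG_N$ has negative Euler characteristic.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $N$ along the section $\Sigma'$ of Section \ref{Sec-spinning}, and insert the block $B$ of Lemma \ref{spinning}. Identify the result with $N$ along flow lines, so that the middle of $B$ becomes $\Sigma$. We obtain a foliation $\sH$ outside the trenches, positively transverse to $\Phi$. We first record two properties of $\sH$.

The first is that, on the boundary of each component $U$ of $\cU$,
\begin{equation}\label{more_Reeb}
a_\epsilon(\sH|_{\partial U})\geq a_\epsilon(\sF|_{\partial U}).
\end{equation}
To see this, consider an inward Reeb annulus of $\sF|_{\partial U}$ of sign $\epsilon$. At each circle of $\partial\Sigma$ within it, the insertion creates a family of closed leaves with a common transverse orientation. These families divide the Reeb annulus into smaller annuli without interior closed leaves. Each smaller annulus contains a positive closed transversal of slope $\epsilon h$, near a copy of $\partial\Sigma'$. The two outermost leaves point toward each other, so the two boundary leaves of at least one smaller annulus do too. This proves \eqref{more_Reeb}.

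For the second property, remove the open floors and ceilings from the leaves of $\sH$, and call the resulting components \emph{cut leaves}. We claim that a compact cut leaf misses the top and the bottom of $B$. Otherwise, its intersection with one of them is $q^{-1}(\Gamma)$, where $\Gamma\subset\Sigma$ is a nonempty finite graph saturated by $\sL$. The graph misses $\partial\Sigma$, because a closed leaf in $\partial N$ cannot cross a parallel curve along which the height is monotone with positive total increase. So $\Gamma$ contains a closed leaf or a cycle of saddle connections. This contradicts Lemma \ref{annuli}, and proves the claim.

We now adjust the holonomy. Mark the following finitely many circles: the boundary circles of the walls of the trenches, the boundary circles of the Reeb annuli of $\sH|_{\partial N}$, and the circles of $\partial\Sigma$. Call a leaf of $\sH$ \emph{marked} if it contains a marked circle. List all the walls, and all the annuli between consecutive marked circles in $\partial N$ that are not Reeb annuli. These are foliated $I$--bundles. Let $f_j$ be their holonomies, and let $E_j$ be the countable set of interior fixed points of $f_j$ that lie on marked leaves. Obtain $\sigma$ from Lemma \ref{absorbing}.

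Blow up every marked leaf to a product, and add the parts over the floors and ceilings to the adjacent trenches. The boundary circles of a cut leaf are homotopic to closed transversals of $\sF$, so no cut leaf is a closed disk. Over each cut leaf in a marked leaf, we can therefore replace the product with the foliated $I$--bundle of Lemma \ref{bundles}. Over the components of $\Sigma$, we stack two copies of that bundle, and keep $\Sigma$ as the middle leaf.

Blowing up orbits inside a gap does not change the conjugacy class of an interval map. So the holonomy of the $j$th listed annulus is now conjugate to
$$\sigma*f_j[E_j,\sigma]*\sigma\sim\sigma.$$
A single closed leaf between adjacent Reeb annuli also becomes a bundle with holonomy $\sigma$. The Reeb annuli keep their directions and signs. The two walls of each trench now have conjugate holonomies, so we fill the trench with a foliated $I$--bundle over an annulus. This defines $\sG_N$. Property (1) holds by construction, and property (2) follows from the above together with \eqref{more_Reeb}.

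Let $K$ be a compact leaf of $\sG_N$. It is assembled from annuli in the trenches and from compact pieces, each of which collapses homeomorphically onto a compact cut leaf of $\sH$. By the claim, each such cut leaf lies either outside $B$, or strictly between the top and the bottom of $B$. If one lies outside, then it is a compact leaf of $\sF|_N$ homeomorphic to $K$, and Lemma \ref{tori} gives $\chi(K)<0$. Otherwise, the fiber projections of all the pieces fit together into a covering map from $K$ to a component of $\Sigma$. Again $\chi(K)<0$, which proves (3).
\end{proof}

It remains to assemble the foliation. By Lemma \ref{refilling}, we extend $\sG_N$ over every component $U$ of $\cU$, by a medley that contains $\cA\cap U$ as leaves and has the class $[\sF|_U]$. Denote the resulting foliation of $M$ by $\sG$. The components of $S=\Sigma\cup\cA$ are leaves of $\sG$ with the given orientation, and so are the components that we set aside. On $N$, both $\sF$ and $\sG$ are positively transverse to $\Phi$. Hence $[\sG]=[\sF]$, by Lemma \ref{gluing}.

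A compact leaf of $\sG$ meets $\cU$ only in annuli, and it meets $N$ in a nonempty union of compact leaves of $\sG_N$. By Lemma \ref{outside}, it has negative Euler characteristic. So $\sG$ has no torus leaf. By Theorem \ref{basic}, it is isotopic to a taut foliation with smooth leaves and continuous tangent planes. This isotopy preserves $[\sG]$, and a final smooth isotopy returns the compact leaves to the original position of $S$.

Theorem \ref{main} is proved. \qed

\section{Applications}\label{Sec-applications}

\begin{proof}[Proof of Corollary \ref{main_face}]
By Theorem \ref{main}, the set in question consists of the classes of exactly those taut foliations $\sF$ that satisfy $\langle e(\sF),[S]\rangle=-\|[S]\|_{\mathrm{Th}}$. The class $-e(\sF)$ always lies in the dual unit ball \cite{Thurston}. The equality says that it lies in the closed face dual to the open face determined by $[S]$. This condition depends only on that open face.
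\end{proof}

\begin{proof}[Proof of Corollary \ref{main_medley}]
Represent $z$ by an incompressible norm-minimizing surface $S$ without sphere components. By Theorem \ref{main}, we may assume that $S$ is an oriented union of leaves of every $\sF_i$. Let $X$ be $M$ cut along $S$, so that $M'$ consists of $m$ copies of $X$ glued cyclically. Following \cite[Section 4]{Liu}, put $\sF_i$ on the $i$th copy. The resulting foliation $\sF'$ has no torus leaf, so it is taut.

The plane fields of $\sF_i$ and $\sF_1$ agree on $\partial X$. They have a difference Euler class $\delta_i\in H^2(X,\partial X;\Integral)$, whose image in $H^2(M;\Integral)$ is $e(\sF_i)-e(\sF_1)$. The class $e(\sF')-\kappa^*e(\sF_1)$ is the sum of the $\delta_i$, each placed on its own copy of $X$. Applying the transfer $\kappa_!$, we obtain
$$\kappa_!e(\sF')=m\cdot e(\sF_1)+\sum_{i=1}^m\left(e(\sF_i)-e(\sF_1)\right)=\sum_{i=1}^m e(\sF_i).$$
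If $b_1(M')=b_1(M)$, then $\kappa_!$ is an isomorphism on real second cohomology, with inverse $\kappa^*/m$. This gives the last assertion.
\end{proof}

\end{document}
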